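# A subcubic bound for the Černý problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every synchronizing automaton with $n$ states has a reset word of length $O(n^3/\log\log n)$. All previous general upper bounds were of order $n^3$. More generally, for any generating set of a transformation monoid of degree $n$, some product of $O(n^3/\log\log n)$ generators lies in the minimal ideal. We also show that in a strongly connected synchronizing automaton every state can be merged with another state by a word of length $O(n^{3/2}\log^2 n)$.

## 1. Introduction

An *automaton* is a set $Q$ of $n$ states together with a finite alphabet whose letters act on $Q$ as maps, written on the right. The *rank* of a word $w$ is $|Qw|$. We write $r$ for the minimum rank of a word. The maps of rank $r$ form the minimal ideal of the transformation monoid generated by the letters [12, §3.1]. A word of rank 1 is a *reset word*, and the automaton is *synchronizing* if it has one. It is *strongly connected* if every state can be sent to every other state by some word.

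The Černý conjecture asserts that a synchronizing automaton has a reset word of length at most $(n-1)^2$, a value attained by Černý's examples [1]. The conjecture is the stated motivation for Steinberg's theory of transformation monoids [12].

### Previous results

The best general upper bounds have been the following.

| Bound | Source |
|---|---|
| $(n^3-n)/6$ | Pin [9] and Frankl [3], 1982–83 |
| about $0.1664\,n^3+O(n^2)$ | Szykuła [13], 2018 |
| about $0.1654\,n^3+o(n^3)$ | Shitov [11], 2019 |

Shitov's bound is recorded as the best known in the surveys [14, 15] and, in December 2026, in [10]. The Pin–Frankl argument also gives a cubic bound for words of minimum rank. Quadratic bounds are known for many special classes [15], and Zhu [16] recently proved the conjecture for one-cluster automata. No general bound of order $o(n^3)$ was known.

### New results

Throughout, $\log$ is the natural logarithm. "Large $n$" means that $n$ exceeds an absolute constant. No bound depends on the alphabet.

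**Theorem 1.** *Every automaton with $n$ states has a word of minimum rank whose length is at most*
$$(2+o(1))\,\frac{n^3}{\log_2\log_2 n}.$$
*In particular, every synchronizing automaton has a reset word of at most this length.*

Let $d(p,q)$ be the least length of a word $w$ with $pw=qw$, and put $d(p,q)=\infty$ if there is no such word. A set $S\subseteq Q$ is *$L$-separated* if $d(p,q)>L$ for all distinct $p,q\in S$. Theorem 1 follows from a power saving for compressing sets of linear size.

**Theorem 2.** *Consider a strongly connected automaton with $n$ states, $n$ large, and let $j\ge0$ be an integer. Every set of more than $\max\{r,\,2n/(j+2)\}$ states contains distinct states $p,q$ with*
$$d(p,q)\le n^{2-4^{-j}}\log^4 n .$$

Call a state $o$ *$L$-isolated in $Qv$* if $o\in Qv$ and $d(o,x)>L$ for all $x\in Qv\setminus\{o\}$. Our main tool is the following theorem.

**Theorem 3.** *Consider a strongly connected automaton with $n$ states, $n$ large. Let $v$ be a word, let $\ell\ge\max\{n,|v|\}$, and let*
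$$L\ge 240\,n\sqrt{\ell}\,\log^2 n .$$
*If some state is $L$-isolated in $Qv$, then every $L$-separated set has at most $r$ states.*

Szykuła asked how long a word must be to merge a prescribed state with some other state ([13, Open Problem 4 of the arXiv version], [14, §2.3]). The obvious bound is quadratic and the conjectured bound is linear. Taking $v$ empty and $r=1$ in Theorem 3 gives a subquadratic bound.

**Corollary 4.** *In a strongly connected synchronizing automaton with $n\ge2$ states, for every state $p$ there is a state $q\ne p$ with $d(p,q)=O(n^{3/2}\log^2n)$.*

### Method

To prove Theorem 3, we use the isolating word to build a long random word along which no pair of states makes much progress towards merging. Linear algebra then forces this word to have minimum rank.

To prove Theorem 2, we show that Jungers' synchronizing probability function [5] must grow. The argument splits according to whether some pair stays close under all short words. Such a pair is a finite-time analogue of the stable pairs of [2]. Weighting preimages by a probability distribution is an idea used in [4] and [12, §10].

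The proofs are self-contained apart from the minimax theorem for finite games.

## 2. Preliminaries

For all states $p,q$ and all words $w$,
$$d(pw,qw)\ \ge\ d(p,q)-|w|. \tag{1}$$
Thus one letter lowers $d$ by at most 1, although it may raise $d$ arbitrarily.

A shortest merging word never repeats an unordered pair, so every finite value of $d$ is at most $\binom n2$. Every set of more than $r$ states contains two distinct states with finite $d$, because a word of rank $r$ is not injective on it.

We write $ow^{-1}=\{p\in Q: pw=o\}$. In a strongly connected automaton we fix, for all $a,b\in Q$, a word $\pi(a,b)$ of length less than $n$ that sends $a$ to $b$.

The next lemma is the standard ascending-chain argument, which goes back to Pin [8]; see also [6].

**Lemma 5.** *If $|Qw|>r$, then $|Qwuw|<|Qw|$ for some word $u$ with $|u|<n$.*

*Proof.* Put $S=Qw$ and $k=|S|$. Extend the action linearly to the real vector space with basis $Q$, and let $[S]=\sum_{q\in S}q$. For a vector $x$ and a set $T\subseteq Q$, let $x(T)$ be the sum of the coordinates of $x$ in $T$.

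The spaces $\operatorname{span}\{[S]u:|u|\le i\}$ form an increasing chain that starts in dimension 1. Once two consecutive spaces agree, the chain is constant. Hence the space with $i=n-1$ contains $[S]u$ for every word $u$.

Suppose that $|Qwuw|=k$ whenever $|u|<n$. For each such $u$, the word $uw$ permutes $S$, so $x=[S]u$ satisfies
$$x(zw^{-1})=x(Q)/k\qquad\text{for all }z\in S.$$
These equations are linear, so they hold for every word $u$. Then $Su$ always meets each of the $k$ disjoint sets $zw^{-1}$. Every word therefore has rank at least $k$, contradicting $k>r$. ∎

## 3. Proof of Theorem 3

If $\ell\ge n^2$, then $L\ge\binom n2$ and the conclusion is immediate. Assume $\ell<n^2$. Define the integers
$$t=|v|+2n,\qquad \Lambda=t+\lceil45\,n\sqrt t\,\log n\rceil,\qquad J=\lfloor2\log_2n\rfloor,\qquad H=(J+1)\Lambda+t+n .$$
We have $2n\le t\le3\ell<3n^2$. For large $n$, we have $\Lambda\le46\,n\sqrt t\log n$ and $J+3\le3\log n$. Therefore
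$$H+n\le(J+3)\Lambda\le138\sqrt3\;n\sqrt\ell\,\log^2n\le L. \tag{2}$$

### 3.1. The random word

Let $o$ be $L$-isolated in $Qv$, and choose a state $o_0$ with $o_0v=o$. For $a,b\in Q$ put
$$g(a,b)=\pi(a,o_0)\,v\,\pi(o,b).$$
This word has length at most $t$ and sends $a$ to $b$. By (1) and (2),
$$b\text{ is }H\text{-isolated in }Q\,g(a,b). \tag{3}$$

For $i\ge1$, let $(a_i,b_i,m_i)$ be independent uniformly random elements of $Q\times Q\times\{1,\dots,2t\}$. The $i$th *block* $B_i$ is the prefix of $g(a_i,b_i)$ of length $\min\{m_i,|g(a_i,b_i)|\}$. Conditioning on a block always means conditioning on its triple.

Call block $i$ *full* if $m_i>t$. This event has probability $1/2$, is independent of $(a_i,b_i)$, and implies $B_i=g(a_i,b_i)$.

Put $W_{i,j}=B_{i+1}\cdots B_j$, with $W_{i,i}$ empty. Let $F(T;h,h')$ be the event that there are indices $0\le i\le j\le T$ and states $p,q$ with
$$d(p,q)>h\qquad\text{and}\qquad d(pW_{i,j},qW_{i,j})\le h'.$$

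The key lemma says that doubling the time horizon costs only $\Lambda$ in distance.

**Lemma 6.** *Let $T,h$ be integers with $1\le T\le n^2$ and $\Lambda\le h\le H$. If $\Pr[F(T;H,h)]\le n^{-2}$, then*
$$\Pr[F(2T;h,h-\Lambda)]\le n^{-2}.$$

### 3.2. Proof of Lemma 6

Let $\mathcal P=\{(p,q)\in Q^2:0<d(p,q)\le h\}$. We shall give the pairs in $\mathcal P$ weights such that any large set of pairs is heavy, while a random trajectory collects little weight.

**Step 1: the weights.** For any states $p,q$, let
$$\zeta_i(p,q)=\min\{k\ge i:\ d(pW_{i,k},qW_{i,k})>h\},$$
with $\min\emptyset=\infty$. Let
$$R_i(p,q)=\frac1n\,\bigl|\{q'\in Q:\ \zeta_i(p,q')\ge\zeta_i(p,q)\}\bigr| .$$
This is the fraction of states that stay within distance $h$ of $p$ at least as long as $q$ does. It depends only on the blocks after block $i$, and its distribution does not depend on $i$.

Define $\kappa(p,q)=\mathbb E\,R_0(p,q)$ for $(p,q)\in\mathcal P$, and $\kappa=0$ outside $\mathcal P$. Then $0\le\kappa\le1$. We claim that
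$$\sum_{(p,q)\in G}\kappa(p,q)\ \ge\ \frac{|G|^2}{2n^2}\qquad\text{for every }G\subseteq\mathcal P. \tag{4}$$

Fix all the blocks. For each $p$, list the $e_p$ states $q$ with $(p,q)\in G$ in nonincreasing order of $\zeta_0(p,q)$. The $k$th state in this list has $R_0(p,q)\ge k/n$. By Cauchy–Schwarz,
$$\sum_{(p,q)\in G} R_0(p,q)\ge\sum_p\frac{e_p^2}{2n}\ge\frac{|G|^2}{2n^2}.$$
Taking expectations proves (4).

**Step 2: weight collected at the ends of blocks.** Fix a starting pair $X_0\in\mathcal P$. Put $X_i=(p_i,q_i)=X_0W_{0,i}$, and let $\tau$ be the first $i$ with $X_i\notin\mathcal P$ (possibly $\tau=\infty$). We show that
$$\mathbb E\sum_{i=1}^{T}\mathbf 1_{\{\tau>i\}}\,\kappa(X_i)\le11\log n. \tag{5}$$
Both $X_i$ and the event $\{\tau>i\}$ are determined by the first $i$ blocks, whereas the function $R_i$ is determined by the later blocks. So the left side of (5) equals $\mathbb E Z$, where
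$$Z=\sum_{i=1}^T\mathbf 1_{\{\tau>i\}}R_i(X_i).$$

We bound $Z$ by exposing the blocks in reverse order. Fix $j\in\{1,\dots,T\}$ and $x\in Q$. For $1\le i\le j$, put
$$K_i(j,x)=\{q\in Q:\ d(x,qW_{i,j})\le h\}.$$
Say that block $i$ *hits* $(j,x)$ if it is full and $b_i\in K_i(j,x)$. Conditional on blocks $i+1,\dots,j$, this has probability $\theta_i=|K_i(j,x)|/(2n)$. Since $(1-\theta)e^\theta\le1$, integrating out blocks $1,2,\dots,j$ in turn gives
$$\mathbb E\prod_{i=1}^j\Bigl(\mathbf 1_{\{\text{block }i\text{ does not hit }(j,x)\}}\;e^{\theta_i}\Bigr)\le1 .$$

Call $(j,x)$ *exceptional* if none of the blocks $1,\dots,j$ hits it and
$$\frac1n\sum_{i=1}^j|K_i(j,x)|>10\log n.$$
By Markov's inequality this has probability at most $n^{-5}$. There are at most $n^3$ choices of $(j,x)$. So, with probability at least $1-2n^{-2}$, no $(j,x)$ is exceptional and $F(T;H,h)$ does not occur.

Consider such an outcome. We claim that $Z\le10\log n$. Put $j=\min\{T,\tau-1\}$ and $x=p_j$. If $j=0$, then $Z=0$, so assume $j\ge1$.

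Suppose that some block $i\le j$ hits $(j,x)$. Both $p_i$ and $q_i$ lie in $QB_i=Q\,g(a_i,b_i)$, and $0<d(p_i,q_i)\le h\le H$. By (3), $p_i\ne b_i$, and then (3) gives $d(p_i,b_i)>H$. On the other hand, $b_i\in K_i(j,x)$ means that
$$d(p_iW_{i,j},\,b_iW_{i,j})\le h .$$
Thus $F(T;H,h)$ occurs, a contradiction. So no block hits $(j,x)$. Since $(j,x)$ is not exceptional,
$$\frac1n\sum_{i=1}^j|K_i(j,x)|\le10\log n .$$

For $1\le i\le j$ we have $\zeta_i(p_i,q_i)>j$. Every state $q'$ counted by $R_i(X_i)$ therefore has $\zeta_i(p_i,q')>j$, and so belongs to $K_i(j,x)$. Hence $R_i(X_i)\le|K_i(j,x)|/n$, which proves the claim.

In every outcome $Z\le T\le n^2$. Thus $\mathbb EZ\le10\log n+2$, which proves (5).

The bound (5) holds for every starting pair in $\mathcal P$. Conditioning on the first $T$ blocks and applying it again gives
$$\mathbb E\sum_{i=1}^{2T}\mathbf 1_{\{\tau>i\}}\,\kappa(X_i)\le22\log n. \tag{6}$$

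**Step 3: weight collected letter by letter.** Define
$$c_i=\mathbf 1_{\{\tau\ge i\}}\sum_{\beta}\kappa(X_{i-1}\beta),\qquad Y=\sum_{i=1}^{2T}c_i,$$
where $\beta$ runs over the nonempty prefixes of $B_i$. We call $Y$ the *cost of the walk from $X_0$*. Each $c_i$ is at most $t$.

Condition on the first $i-1$ blocks and on $a_i,b_i$. Each nonempty prefix of $g(a_i,b_i)$ then equals $B_i$ with probability at least $1/(2t)$. Since $\kappa$ vanishes outside $\mathcal P$,
$$\mathbb E c_i\le2t\,\mathbb E\bigl[\mathbf 1_{\{\tau\ge i\}}\kappa(X_i)\bigr]=2t\,\mathbb E\bigl[\mathbf 1_{\{\tau> i\}}\kappa(X_i)\bigr].$$
By (6), $\mathbb EY\le M:=44\,t\log n$ for every starting pair.

The restarting argument familiar from Khas'minskii's lemma [7] turns this into a tail bound. Let $f(z)$ be the maximum of $\Pr[Y>z]$ over all starting pairs in $\mathcal P$. Let $\sigma$ be the first index at most $2T$ with $c_1+\dots+c_\sigma>2M$. By Markov's inequality, $\sigma$ exists with probability at most $1/2$.

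When $\sigma$ exists, the cost up to $\sigma$ is at most $2M+t$. If $\tau\le\sigma$, the remaining cost is zero. Otherwise it is at most the cost of the walk from $X_\sigma$ that uses the next $2T$ blocks, and these blocks are independent of the past. Hence
$$f(z+2M+t)\le f(z)/2\qquad\text{for all }z\ge0.$$
Apply this $\lceil7\log_2n\rceil\le11\log n$ times, and use $2M+t\le89\,t\log n$. We obtain
$$\Pr[Y>1000\,t\log^2n]\le n^{-7}.$$

The same bound holds for a walk that starts at time $i$ and uses blocks $i+1,\dots,i+2T$. There are at most $2n^4$ choices of a starting time in $\{1,\dots,2T\}$ and a starting pair in $\mathcal P$. So, with probability at least $1-n^{-2}$,
$$\text{all these walks have cost at most }1000\,t\log^2n. \tag{7}$$

**Step 4: a descent by $\Lambda$ costs too much.** Suppose that $F(2T;h,h-\Lambda)$ occurs. Choose witnesses $i,j,p,q$ with $j-i$ minimal, and follow the pair $(p,q)$ from time $i$.

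By minimality, its distance lies in $(h-\Lambda,h]$ at each of the times $i+1,\dots,j-1$. Since $h\ge\Lambda$, the pair is in $\mathcal P$ at these times. By (1), its distance at time $i+1$ is at least $h+1-t>h-\Lambda$. In particular, $j\ge i+2$.

Now read $B_{i+2}\cdots B_j$ one letter at a time. The distance falls by at most 1 per letter and ends at a value at most $h-\Lambda$. So it takes each of the $\Lambda-t$ values
$$h-t,\ h-t-1,\ \dots,\ h-\Lambda+1$$
after some nonempty prefix. This gives $\Lambda-t$ distinct pairs in $\mathcal P$. All of them are counted in the cost of the walk that starts from $(p,q)B_{i+1}$ at time $i+1$. By (4), that cost is at least
$$\frac{(\Lambda-t)^2}{2n^2}\ge\frac{45^2}{2}\,t\log^2n>1000\,t\log^2n .$$
Thus (7) fails. This proves Lemma 6. ∎

### 3.3. End of the proof of Theorem 3

Put $h_k=H-t-k\Lambda$ for $0\le k\le J$, so that $h_J=\Lambda+n$. By (1), the event $F(1;H,h_0)$ is empty. Also
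$$F(2^{k+1};H,h_{k+1})\subseteq F(2^{k+1};h_k,h_{k+1}).$$
Lemma 6 and induction therefore give $\Pr[F(2^k;H,h_k)]\le n^{-2}$ for all $k\le J$.

Let $N=2^J$, so that $n^2/2<N\le n^2$. We have shown that
$$\Pr[F(N;H,\Lambda+n)]\le n^{-2}.$$
This event contains $F(N;H,\Lambda)$. One more application of Lemma 6, with $h=\Lambda$, gives
$$\Pr[F(2N;\Lambda,0)]\le n^{-2}.$$

Say that block $i$ *selects* the state $p$ if it is full and $a_i=pW_{0,i-1}$. Given the earlier blocks, this has probability $1/(2n)$. So the probability that some state is selected by none of the first $N$ blocks is at most $ne^{-n/4}$.

For large $n$ we can therefore fix an outcome in which every state is selected by one of the first $N$ blocks, and neither $F(N;H,\Lambda+n)$ nor $F(2N;\Lambda,0)$ occurs. The word $W=W_{0,N}$ has two properties.

**(a)** *If $pW=qW$, then $d(p,q)\le\Lambda$.* This holds because $F(2N;\Lambda,0)$ does not occur.

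**(b)** *The set $QW$ is $(\Lambda+n)$-separated.* Suppose that $pW\ne qW$, and let block $i\le N$ select $p$. Then $pW_{0,i}=b_i$, and $qW_{0,i}$ is a different element of $QB_i$. By (3), their distance exceeds $H$. Since $F(N;H,\Lambda+n)$ does not occur, $d(pW,qW)>\Lambda+n$.

Suppose that $|QW|>r$. By Lemma 5 there are distinct $x,x'\in QW$ and a word $u$ with $|u|<n$ such that $xuW=x'uW$. By (a), $d(xu,x'u)\le\Lambda$. Hence $d(x,x')<\Lambda+n$, contradicting (b).

So $W$ has rank $r$. Any set of more than $r$ states contains two distinct states with the same image under $W$. By (a) and (2), their distance is at most $\Lambda\le L$. This proves Theorem 3. ∎

## 4. Growth of the synchronizing probability function

In this section the automaton is strongly connected. For real $t\ge0$, define
$$\varphi(t)=\min_y\ \max_{|v|\le t,\ o\in Q}\ y(ov^{-1}),$$
where $y$ ranges over the probability distributions on $Q$. This is the synchronizing probability function of Jungers [5].

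The empty word shows that $\varphi(t)\ge1/n$. Taking $y$ uniform on a nonempty set $S$ shows that
$$\varphi(t)\le1/|S|\qquad\text{if }S\text{ is }t\text{-separated}. \tag{8}$$
By the minimax theorem, there is a probability distribution $\nu$ on pairs $(v,o)$ with $|v|\le t$ such that
$$\Pr_{(v,o)\sim\nu}[\,pv=o\,]\ge\varphi(t)\qquad\text{for every }p\in Q. \tag{9}$$

**Proposition 7.** *Let $n$ be large and $t\ge n$, and suppose that*
$$t':=n^{3/2}\,t^{1/4}\log^3n\le n^2.$$
*If some $t'$-separated set has more than $r$ states, then*
$$\varphi(t')\ge\varphi(t)+\frac1{2n}.$$

*Proof.* Write $\varphi=\varphi(t)$ and fix $\nu$ as in (9). Suppose that the conclusion fails. Then there is a distribution $y$ such that
$$y(ow^{-1})<\varphi+\frac1{2n}\le\frac32\varphi\qquad\text{for all }o\in Q\text{ and }|w|\le t'. \tag{10}$$

Put
$$m=\lceil\log_2n\rceil,\qquad s=2t(m+1),\qquad L=t'/2 .$$
The assumption $t'\le n^2$ gives $t\le n^2/\log^{12}n$. So, for large $n$, we have $s\le3t\log n\le n^2$, and hence
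$$t\le s\le n\sqrt s\le n^{3/2}s^{1/4}\le2t'(\log n)^{-11/4}.$$
It follows that, for large $n$,
$$6n\sqrt s\le L/2\qquad\text{and}\qquad 240\,n\,(6n\sqrt s)^{1/2}\log^2n\le L/2. \tag{11}$$

We derive a contradiction in each of two complementary cases.

### Case 1: some pair $(a,b)$ satisfies $0<d(aw,bw)\le L$ for all $|w|\le s$

For $0\le j\le m+1$, let
$$E_j=\{(p,q):\ 0<d(pw,qw)\le L\text{ for all }|w|\le s-2tj\}.$$
These relations are symmetric and increase with $j$, and $(a,b)\in E_0$. For $j\le m$, every word of length at most $2t$ maps $E_j$ into $E_{j+1}$. Put
$$\Delta_j=\min_{q\in Q}\ \Pr_{(v,o)\sim\nu}[(qv,o)\in E_j].$$

We first show that $\Delta_1\ge1/n$. Given $q$, let $q'=b\,\pi(a,q)$. For every word $v$ with $|v|\le t$, the pair $(qv,q'v)=(a,b)\pi(a,q)v$ lies in $E_1$. By (9), $q'v=o$ with probability at least $1/n$, as required.

Since $\Delta_{m+1}\le1$, there is a $j\in\{1,\dots,m\}$ with $\Delta_{j+1}\le2\Delta_j$. Fix this $j$, and let $q^*$ be a state attaining the minimum that defines $\Delta_{j+1}$.

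For $(v,o)\sim\nu$, consider the disjoint sets
$$A=ov^{-1},\qquad P=\{p:(pv,o)\in E_j\}.$$
We have $\mathbb E\,y(A)\ge\varphi$ and $\mathbb E\,y(P)\ge\Delta_j$. So we can fix $(v,o)$ with
$$y(A)+\frac{\varphi\,y(P)}{2\Delta_j}\ge\frac32\varphi. \tag{12}$$
By (10), $y(P)>0$. Put $w=v\,\pi(o,q^*)$. This word sends every state of $A$ to $q^*$.

Now draw $(v',o')\sim\nu$, and let $P'=\{p\in P:pwv'=o'\}$. By (9),
$$\mathbb E\,y(P')\ge\varphi\,y(P).$$
If $p\in P'$, then the word $\pi(o,q^*)v'$ maps $(pv,o)\in E_j$ to $(o',q^*v')$. This pair therefore lies in $E_{j+1}$. By the choice of $q^*$,
$$\Pr[P'\ne\emptyset]\le\Delta_{j+1}\le2\Delta_j.$$
Hence we can fix $(v',o')$ with
$$y(P')\ge\frac{\varphi\,y(P)}{2\Delta_j}>0 .$$

For this choice, $d(o',q^*v')\le L$. Let $z$ be a word of length at most $L$ that merges these two states. The word $wv'z$ sends all of $A\cup P'$ to one state, and its length is at most $3t+L\le t'$. By (12), $y(A\cup P')\ge\frac32\varphi$. This contradicts (10).

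### Case 2: for every pair $(p,q)$, some word $w$ with $|w|\le s$ satisfies $pw=qw$ or $d(pw,qw)>L$

Define
$$C(w,o)=\{p\in Q:\ 0<d(pw,o)\le L\},\qquad D=\lceil n/\sqrt s\,\rceil .$$
Since $s\le n^2$, we have $D\le2n/\sqrt s$.

**Claim.** *If $|w|\le4n\sqrt s$ and $o\in Qw$, then $|C(w,o)|\ge D$.*

Suppose not. We build a word $z$, starting from the empty word and treating the states $p\in C(w,o)$ in turn. For each $p$, append a word of length at most $s$ that either merges the current pair $(pwz,oz)$ or makes its distance exceed $L$. At the end,
$$|z|\le Ds\le2n\sqrt s\le L/2.$$

Every pair $(pw,o)$ with $p\in Q$ has, at some stage, either been merged or had distance greater than $L$. For $p\notin C(w,o)$ this was already so at the start. By (1), the state $oz$ is $(L/2)$-isolated in $Qwz$.

Since $|wz|\le6n\sqrt s$, Theorem 3 and (11) show that every $(L/2)$-separated set has at most $r$ states. This contradicts the hypothesis of the proposition and proves the claim.

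Let $k=\lceil2\sqrt s\,\rceil$. Choose $(v,o)\sim\nu$ and uniformly random states $a_1,b_1,\dots,a_k,b_k$, all independently. Put
$$U_i=\pi(a_i,b_i)\quad(1\le i\le k),\qquad V_i=U_{i+1}\cdots U_k\,v\quad(0\le i\le k).$$
Each $V_i$ has length at most $kn+t\le4n\sqrt s$.

Let $A=oV_0^{-1}$. Conditioning on $U_1,\dots,U_k$ and applying (9) gives $\mathbb E\,y(A)\ge\varphi$. By (10), $y(A)\le\frac32\varphi$ in every outcome. Thus
$$\Pr[A\ne\emptyset]\ge2/3.$$

Call an index $i\in\{1,\dots,k\}$ *successful* if $b_i\in C(V_i,o)$. Expose $(v,o)$ first, and then the pairs $(a_i,b_i)$ in decreasing order of $i$. Whenever $o\in QV_i$, the claim shows that $i$ is successful with conditional probability at least $D/n$. If $A\ne\emptyset$, then $o\in QV_i$ for every $i$. Therefore
$$\Pr[A\ne\emptyset\text{ and no index is successful}]\le(1-D/n)^k\le e^{-2}.$$
So a successful index exists with probability at least $2/3-e^{-2}>1/2$.

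If there is a successful index, let $I$ be the largest one and put
$$G=a_I\,(U_1\cdots U_{I-1})^{-1}.$$
Otherwise put $G=\emptyset$.

The event $\{I=i\}$ depends only on $(v,o)$, on $b_i$, and on the pairs with index greater than $i$. It is therefore independent of $(a_i,U_1,\dots,U_{i-1})$. The preimages of the $n$ states under any fixed word partition $Q$, so the preimage of the uniformly random state $a_i$ has expected $y$-weight $1/n$. Hence
$$\mathbb E\,y(G)=\frac1n\sum_{i=1}^k\Pr[I=i]>\frac1{2n}.$$

We can thus fix an outcome with
$$y(A)+y(G)>\varphi+\frac1{2n}.$$
By (10), $G\ne\emptyset$. The word $V_0$ sends every state of $A$ to $o$ and every state of $G$ to $b_IV_I$. Since $I$ is successful, $0<d(b_IV_I,o)\le L$. Thus $A$ and $G$ are disjoint, and some word of length at most $|V_0|+L\le t'$ sends all of $A\cup G$ to one state. This contradicts (10) and completes the proof of Proposition 7. ∎

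## 5. Proofs of Theorems 2 and 1

**Proof of Theorem 2.** Put $t_i=n^{2-4^{-i}}\log^4n$. This sequence is increasing, $t_0\ge n$, and
$$t_{i+1}=n^{3/2}\,t_i^{1/4}\log^3n .$$

Let $S$ be a $t_j$-separated set with $|S|>r$. Some two distinct states of $S$ have finite distance, so $t_j<n^2$. The set $S$ is also $t_i$-separated for every $i\le j$. Hence Proposition 7 applies with $t=t_i$ for $i=0,\dots,j-1$. Together with (8), it gives
$$\frac1{|S|}\ge\varphi(t_j)\ge\frac1n+\frac j{2n}.$$
Thus $|S|\le2n/(j+2)$. The threshold for $n$ is the one in Proposition 7, so it does not depend on $j$. ∎

**Proof of Theorem 1.** First suppose that the automaton is strongly connected. Take
$$j=\Bigl\lfloor\log_4\frac{\log n}{6\log\log n}\Bigr\rfloor=\Bigl(\frac12+o(1)\Bigr)\log_2\log_2n .$$
Then $n^{-4^{-j}}\le(\log n)^{-6}$, so $t_j\le n^2/\log^2n$.

Start with $S=Q$. While $|S|>r$, apply a shortest word that merges two states of $S$, and replace $S$ by its image.

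There are fewer than $n$ steps with $|S|>2n/(j+2)$. By Theorem 2, each uses at most $t_j$ letters. There are at most $2n/(j+2)$ other steps, and each uses at most $n^2/2$ letters. The resulting word has rank $r$ and length at most
$$\frac{n^3}{\log^2n}+\frac{n^3}{j+2}=(2+o(1))\frac{n^3}{\log_2\log_2n}.$$

Now consider an arbitrary automaton. Let $Q_1,\dots,Q_k$ be its minimal nonempty invariant subsets. They are disjoint, and each is a strongly connected automaton. Let $Q_i$ have $n_i$ states and minimum rank $r_i$, and let $w_i$ be a shortest word of rank $r_i$ on $Q_i$.

Every state can be sent into the invariant set $\bigcup_i Q_i$ by a word of length less than $n$. Treating the states in turn gives a word $w_0$ of length at most $n^2$ with $Qw_0\subseteq\bigcup_i Q_i$. The word $w_0w_1\cdots w_k$ has rank at most $\sum_i r_i$. Every word has rank at least $\sum_i r_i$, so this rank is the minimum.

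If $n_i\le\sqrt n$, then $|w_i|\le n_i^3\le n_in$. If $n_i>\sqrt n$, the strongly connected case applies and $\log_2\log_2n_i\ge\log_2\log_2n-1$. In both cases, uniformly in $i$,
$$|w_i|\le(2+o(1))\,\frac{n_i\,n^2}{\log_2\log_2n}.$$
Summing over $i$, using $\sum_i n_i\le n$, and adding $|w_0|\le n^2$ proves the theorem. ∎

## 6. Remarks

Randomness is used only in the analysis. For strongly connected automata, the usual greedy compression algorithm attains the bound of Theorem 1, however it breaks ties. Applying it to each $Q_i$ finds a word satisfying Theorem 1 in deterministic polynomial time for any automaton.

We have not proved the Černý conjecture, nor a bound $O(n^{3-c})$ with fixed $c>0$. The improvement is asymptotic, and we have not optimized the constants or the threshold for $n$. The saving is a factor of order $\log\log n$ because each use of Proposition 7 gains $1/(2n)$ but replaces $t/n^2$ by roughly its fourth root.

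## References

1. J. Černý, Poznámka k homogénnym experimentom s konečnými automatmi, *Mat.-Fyz. Časopis Sloven. Akad. Vied* 14 (1964), 208–216.
2. K. Culik II, J. Karhumäki and J. Kari, A note on synchronized automata and road coloring problem, *Internat. J. Found. Comput. Sci.* 13 (2002), 459–471.
3. P. Frankl, An extremal problem for two families of sets, *European J. Combin.* 3 (1982), 125–127.
4. J. Friedman, On the road coloring problem, *Proc. Amer. Math. Soc.* 110 (1990), 1133–1135.
5. R. M. Jungers, The synchronizing probability function of an automaton, *SIAM J. Discrete Math.* 26 (2012), 177–192.
6. J. Kari, Synchronizing finite automata on Eulerian digraphs, *Theoret. Comput. Sci.* 295 (2003), 223–232.
7. R. Z. Khas'minskii, On positive solutions of the equation $\mathfrak Au+Vu=0$, *Theory Probab. Appl.* 4 (1959), 309–318.
8. J.-É. Pin, Utilisation de l'algèbre linéaire en théorie des automates, *Actes du 1er Colloque AFCET-SMF de Mathématiques Appliquées* (1978), 85–92.
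9. J.-É. Pin, On two combinatorial problems arising from automata theory, *Ann. Discrete Math.* 17 (1983), 535–548.
10. E. Rodaro and R. Venturi, On the structure of possible minimal counterexamples to the Černý conjecture, arXiv:2612.02285 (2026).
11. Y. Shitov, An improvement to a recent upper bound for synchronizing words of finite automata, *J. Autom. Lang. Comb.* 24 (2019), 367–373.
12. B. Steinberg, A theory of transformation monoids: combinatorics and representation theory, *Electron. J. Combin.* 17 (2010), R164.
13. M. Szykuła, Improving the upper bound on the length of the shortest reset words, *STACS 2018*, LIPIcs 96, 56:1–56:13; extended version arXiv:1702.05455.
14. M. Szykuła, Synchronizing automata: open problems, *EPTCS* 451 (2026), 33–47; arXiv:2608.24245.
15. M. V. Volkov, List of results on the Černý conjecture and reset thresholds for synchronizing automata, arXiv:2508.15655.
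16. Y. Zhu, The Černý conjecture for one-cluster automata via annular spectral descent, arXiv:2607.19675 (2026).
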